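\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{maintheorem}[theorem]{Main Theorem}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{df}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[Higher Tails and Hyperbolic Homology Spheres]{Higher Tails of the Colored Jones Polynomial and Hyperbolic Homology Spheres}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the Witten--Reshetikhin--Turaev invariants of $1/r$ surgery on a closed homogeneous braid are the radial limits of the Gukov--Manolescu $q$-series, provided that $r$ is large and the roots of the Alexander polynomial satisfy one inequality. For positive braids this series is assembled from the higher tails of the colored Jones polynomial. As an application, the radial limit conjecture of Gukov, Pei, Putrov and Vafa holds for hyperbolic homology spheres of arbitrarily large volume.
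\end{abstract}

\maketitle

\section{Introduction}

The lowest coefficients of the colored Jones polynomial $J_{K,N}(q)$ of an $A$-adequate knot stabilize as $N$ grows, and their limit is a power series, the tail \cite{Arm13}. Armond and Dasbach proved that the tail depends only on the reduced all-$A$ graph, and that it equals $1$ exactly when the all-$A$ surface is a fiber \cite{AD13}. So the tail of a closed positive braid carries no information. But the stabilization continues: further blocks of stable coefficients appear near $q^N, q^{2N},\dots$. These \emph{higher tails} were found for alternating links by Garoufalidis and L\^e \cite{GL15}. For a positive braid their generating function is the two-variable series of Gukov and Manolescu \cite{GM, Par20}, which Park has extended to all homogeneous braids \cite{Par21}.

One would like to know what topology such $q$-series contain. In the simplest cases tails are theta functions or false theta functions \cite{AD11}, and Lawrence and Zagier discovered that a false theta function has the Witten--Reshetikhin--Turaev (WRT) invariants of the Poincar\'e sphere as its limits at roots of unity \cite{LZ}. Gukov, Pei, Putrov and Vafa conjectured that other $3$-manifolds have such a series $\widehat Z$ \cite{GPPV}, and Gukov and Manolescu proposed a formula for it for surgeries on knots \cite{GM}. The conjecture is a theorem for Seifert fibered homology spheres \cite{Hik, AM} and for negative definite plumbed manifolds \cite{Mur}, none of which is hyperbolic. Surgeries on knots were studied in \cite{CGP} with a regularized limit in place of the radial one. Wheeler found that the conjecture fails for $-1/2$ surgery on the figure-eight knot \cite{Whe}. To our knowledge it has not been proved for any hyperbolic manifold. The aim of this paper is to prove it for infinitely many.

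\begin{example}\label{ex:trefoil}
For the right-handed trefoil the polynomials $q^{1-N}J_{K,N}(q)$ are:
\begin{center}
\begin{tabular}{|l|l|}
\hline
$N=2$ & $1+q^2-q^3$\\
$N=3$ & $1+q^3-q^5+q^6-q^7-q^8+q^9$\\
$N=4$ & $1+q^4-q^7+q^8-q^{10}-q^{11}+q^{12}+\dots$\\
$N=5$ & $1+q^5-q^9+q^{10}-q^{13}-q^{14}+q^{15}+\dots$\\
\hline
\end{tabular}
\end{center}
With $x=q^N$ the pattern is $1+x+(1-q^{-1})x^2+(1-q^{-1}-q^{-2})x^3+\dots$. Multiply by $1-x$ and replace $x^m$ by $q^{m(m+1)}(q^{-m}-q^{m+1})$. The result is
$$1-q-q^3-q^7+q^8+q^{14}+q^{20}+\dots,$$
the series of Lawrence and Zagier. At a root of unity $\zeta$ its radial limit is $2\zeta(\zeta-1)$ times the WRT invariant of $+1$ surgery on the trefoil.
\end{example}

We will show that the same recipe works for $1/r$ surgery on a closed homogeneous braid, at all roots of unity at once and to all orders, although no modular transformation law is available. There are two restrictions: $r$ must be large, and the Alexander polynomial must have no root near the positive real axis. We do not treat knots that are not closures of homogeneous braids.

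The proof uses Park's inverted state sum \cite{Par21} and Rozansky's idea of expanding a state sum around the Burau representation \cite{Roz}. Rational expansions at roots of unity appear in \cite{Wil, GW}, factorial bounds for perturbative invariants in \cite{GL08}, and Laplace transforms with values in the Habiro ring in \cite{BBL}. What we add are estimates that are uniform in the order of the root of unity, and a contour integral that turns them into radial limits.

\section{The Main Theorem}

\subsection{The higher tails and the series $Z_{K,r}$}

We normalize $J_{K,N}(q)$ as in \cite{AD13}: it is $1$ for the unknot, and $q=A^{-4}$. We write $(y;q)_k=\prod_{p=0}^{k-1}(1-yq^p)$, $(q)_k=(q;q)_k$, and $[n]=(q^{n/2}-q^{-n/2})/(q^{1/2}-q^{-1/2})$.

A braid is \emph{homogeneous} if each generator $\sigma_l$ occurs in it with only one sign. Positive braids and alternating braids are examples. Throughout, $K$ is a non-trivial knot that is the closure of a homogeneous braid $\beta$ with $\nu$ strands, $c$ crossings and writhe $\omega$. Its genus is $g=(c-\nu+1)/2$, and its Alexander polynomial is $\Delta_K$.

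By \cite{Roz} there are unique rational functions $G_p(x)$, regular at $x=1$, with
\begin{equation}\label{eq:MMR}
J_{K,N}(e^{-h})=\sum_{p\ge0}h^p\,G_p(e^{-Nh})\qquad\text{for all }N.
\end{equation}
By \cite{Par21} there is a unique series $G(x,q)\in\Z[q^{\pm1}][[x]]$ with $G(x,e^{-h})=\sum_p h^pG_p(x)$. We recall its construction in Section \ref{sec:state}. For positive braids it is the generating function of the higher tails:

\begin{prop}\label{prop:tails}
Let $\beta$ be positive, and write $G(x,q)=(x/q)^g\sum_{m\ge0}\Phi_m(q)x^m$. Then $\Phi_0=1$, and for each $m$ the lowest degree of
$$q^{-g(N-1)}J_{K,N}(q)-\sum_{\mu\le m}\Phi_\mu(q)\,q^{\mu N}$$
is at least $(m+1)N-O(1)$ as $N\to\infty$.
\end{prop}

\begin{df}
Put $F(x,q)=(x^{-1}-1)\,G(x,q)=\sum_{m\ge0}f_m(q)x^m$, and for a positive integer $r$ put
$$Z_{K,r}(q)=-\frac12\sum_{m\ge0}f_m(q)\,q^{rm(m+1)}\,[2m+1].$$
\end{df}

The conventions of \cite{GM} differ from ours by a mirror image. Up to a constant, a power of $q$ and the factor $1-q$, the series $Z_{K,r}$ is their $\widehat Z$ for $-1/r$ surgery on the mirror image of $K$. The series in Example \ref{ex:trefoil} is $2q(q-1)Z_{K,1}(q)$.

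Let $\tau_\zeta(Y)$ be the $SU(2)$ WRT invariant of an integral homology sphere $Y$ at a root of unity $q=\zeta$, with $\tau_\zeta(S^3)=1$ and $\tau_1(Y)=1$. We use the following results of Habiro \cite{Hab}. An element of the ring $\varprojlim\Z[q]/((q)_n)$ has a value and a Taylor series at every root of unity, and it is determined by its values. There is an element $I_Y$ of this ring with $I_Y(\zeta)=\tau_\zeta(Y)$ for all $\zeta$. Its Taylor series at $1$ is the Ohtsuki series of $Y$.

\begin{maintheorem}\label{main}
Suppose that every root of $\Delta_K$ has the form
\begin{equation}\label{eq:roots}
e^s\quad\text{with}\quad |\re s|<|\im s|\le\pi .
\end{equation}
Then there is an $r_0$ such that the following holds for all integers $r\ge r_0$, with $Y=S^3_{1/r}(K)$. The series $2Z_{K,r}(q)$ is a Laurent series with integer coefficients that converges for $0<|q|<1$, and for every root of unity $\zeta$
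$$\lim_{h\to0^+}Z_{K,r}(\zeta e^{-h})=\tau_\zeta(Y).$$
Moreover, $Z_{K,r}(\zeta e^{-h})$ has an asymptotic expansion to all orders in $h$, and it is the Taylor series of $I_Y(\zeta e^{-h})$.
\end{maintheorem}

\begin{remark}
The number $r_0$ does not depend on $\zeta$. The hypotheses pass to the mirror image, so the theorem also covers $-1/r$ surgery, with the orientation reversed. Condition \eqref{eq:roots} holds if all roots lie on the unit circle. It fails for the figure-eight knot, in agreement with \cite{Whe}. Heuristically a root $e^s$ contributes a term of size about $|\exp(s^2/4rh)|$, so we expect that a root with $|\re s|>|\im s|$ destroys the limit. We do not prove this.
\end{remark}

We postpone the proof to Section \ref{sec:proof} and turn to hyperbolic examples.

\begin{cor}\label{cor:small}
Let $K$ be the alternating knot $6_3$ or the $(-2,3,7)$ pretzel knot. For all large $r$ the homology sphere $S^3_{1/r}(K)$ is hyperbolic, and its WRT invariants are the radial limits of $Z_{K,r}$.
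\end{cor}

\begin{proof}
These knots are the closures of $\sigma_1^2\sigma_2^{-1}\sigma_1\sigma_2^{-2}$ and $\sigma_1\sigma_2^2\sigma_1^2\sigma_2^7$. Both are hyperbolic, so their long fillings are hyperbolic \cite{Thu}. The roots of $\Delta_{6_3}=x^2-3x+5-3x^{-1}+x^{-2}$ satisfy $2\cosh s=(3\pm i\sqrt3)/2$, so $|\re s|=0.54\ldots$ and $|\im s|=0.86\ldots$. The Alexander polynomial of the pretzel knot is Lehmer's polynomial evaluated at $-x$ \cite{Hir}. It has eight roots on the unit circle and the two roots $-(1.176\ldots)^{\pm1}$. So \eqref{eq:roots} holds in both cases.
\end{proof}

\begin{cor}
There are hyperbolic homology spheres of arbitrarily large volume whose WRT invariants are the radial limits of their series $Z_{K,r}$.
\end{cor}

\begin{proof}
Let $K_n$ be the closure of $(\sigma_1^3\sigma_2^3)^n$, with $n$ prime to $3$. The reduced Burau matrix of $\sigma_1^3\sigma_2^3$ has determinant $x^6$ and trace $x(1-x+x^2)^2-2x^3$. For $x=e^s$ its eigenvalues are therefore $x^3e^{\pm2\mu}$, where $\cosh\mu=\cosh s-\frac12$. At a root of $\Delta_{K_n}$ one eigenvalue is an $n$-th root of unity, so $2|\re\mu|=3|\re s|$.

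Suppose that such a root has $|\im s|\le|\re s|=a$. Then $a>0$ because $\Delta_{K_n}(1)\neq0$. The number $\delta=\cosh s-1$ satisfies $|\delta|=\cosh a-\cos(\im s)\le\cosh a-1+a^2/2$. Hence
$$2\cosh(\re\mu)=|\delta-\tfrac12|+|\delta+\tfrac32|\le2\cosh a+a^2<2\cosh(3a/2),$$
a contradiction. Thus $K_n$ satisfies \eqref{eq:roots}.

At $x=-1$ the trace is $-7$, so $\sigma_1^3\sigma_2^3$ is pseudo-Anosov, and the union of its closure and its axis is a hyperbolic link. For large $n$ the orbifold filling with cone angle $2\pi/n$ along the axis is hyperbolic, and its volume is bounded below \cite{Thu}. The complement of $K_n$ is an $n$-fold cover of this orbifold, so its volume tends to infinity. Now take $r$ large for each $n$.
\end{proof}

\section{Proof of Main Theorem}\label{sec:proof}

In this section $\zeta$ is a root of unity of order $\ell$. The letter $C$ denotes constants that depend only on $\beta$, and never on $\zeta$ or $r$.

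\subsection{State sums}\label{sec:state}

Draw $\beta$ upwards, with strands in positions $1,\dots,\nu$, and close it on the right. At a positive crossing the over-strand runs from left to right. The crossings cut the diagram into $2c$ arcs. The closing arc in position $1$ is the \emph{base arc}.

A \emph{state} $\sigma$ labels the arcs by non-negative integers, with $0$ on the base arc, subject to the following rule. If the labels at a crossing change from $i$ to $i'$ along the over-strand and from $j$ to $j'$ along the under-strand, then $k:=i-i'=j'-j\ge0$. Let $a$ be the sum of the labels on the closing arcs, let $\eps$ denote the sign of a crossing, and put
$$W_\sigma(x,q)=(x/q)^{\frac{\omega-\nu+1}2}\,q^{a}\prod_{\text{crossings}}\binom{i}{k}_{\!q^{\eps}}\big(x^\eps q^{-\eps(j+1)};q^{-\eps}\big)_k\,\big(xq^{-j'-1}\big)^{\eps i'},$$
where $\binom ik_q=(q)_i/((q)_k(q)_{i-k})$. The $R$-matrix formula for the colored Jones polynomial \cite{KM} says that
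\begin{equation}\label{eq:R}
J_{K,N}(q)=\sum_\sigma W_\sigma(q^N,q),
\end{equation}
summed over the states with all labels less than $N$. See \cite{Par20, Par21} for this form, with $x$ and $q$ inverted.

\begin{lem}\label{lem:finite}
\begin{enumerate}
\item If some label of $\sigma$ is at least $N$, then $W_\sigma(q^N,q)=0$.
\item Any given power of the ideal $(h,x^\ell-1)\subset\C[x^{\pm1}][[h]]$ contains $W_\sigma(x,\zeta e^{-h})$ for all but finitely many $\sigma$.
\end{enumerate}
\end{lem}

\begin{proof}
Follow the knot from the base arc. The label increases only at under-passes, by $k$. When it first reaches $N$ we have $j<N\le j+k$, and the factor $(\,\cdot\,;q^{-\eps})_k$ vanishes. This proves (1). It also shows that all labels are at most $\sum k$, so only finitely many states have bounded $k$'s. Any $\ell$ consecutive factors of $(\,\cdot\,;q^{-\eps})_k$ multiply to $1-x^{\eps\ell}$ modulo $h$. This proves (2).
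\end{proof}

We now rewrite the weights on a directed graph. Its vertices are the arcs. Each crossing contributes four edges, each with a multiplicity $b_e$ and a weight $u_e(x)$:
\begin{center}
\begin{tabular}{|l|l|c|c|}
\hline
from & to & $b_e$ & $u_e(x)$\\
\hline
incoming over-arc & outgoing over-arc & $i'$ & $x^\eps$\\
incoming over-arc & outgoing under-arc & $k-t$ & $1$\\
incoming over-arc & outgoing under-arc & $t$ & $-x^\eps$\\
incoming under-arc & outgoing under-arc & $j$ & $1$\\
\hline
\end{tabular}
\end{center}
Delete the base arc and the edges incident to it. Let $\deg e$ be the exponent of $x$ in $u_e(x)$, and let $\deg b=\sum_e b_e\deg e$. Let $M$ be the adjacency matrix with weights $u_e$. For $u_e=u_e(x)$ each crossing contributes a Burau matrix, so $\det(I-M)$ equals $\Delta_K(x)$ up to a unit.

A \emph{circulation} is an integer vector $b=(b_e)$ whose inflow and outflow agree at every vertex $v$. Their common value is denoted $n_v$. A non-negative circulation is a state together with a choice of $0\le t\le k$ at each crossing. By the $q$-binomial theorem, $W_\sigma$ is the sum over these choices of
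\begin{equation}\label{eq:w}
w(b)=x^{\frac{\omega-\nu+1}2+\deg b}\;q^{B(b)}\;\frac{\prod_v(q)_{n_v}}{\prod_e(q)_{b_e}}\prod_{\text{crossings}}(-1)^tq^{-\eps t(t-1)/2},
\end{equation}
where $B$ is a fixed polynomial of degree at most $2$ with integer coefficients.

A \emph{multicycle} is a union, possibly empty, of directed cycles with no common vertices. We identify it with its circulation of zeros and ones. Let $c_-$ be the number of negative crossings.

\begin{lem}\label{lem:multi}
There is a unique multicycle $\Pi$ of minimal degree, and $\deg\Pi=-c_-$.
\end{lem}

\begin{proof}
At the crossings between two given positions, a multicycle moves left as often as it moves right, and all these crossings have the same sign. So we may give degree $\eps/2$ to both edges that change position. A positive crossing then contributes at least $0$. Equality holds if it is unused, or if only the edge of degree $0$ on its left side is used. A negative crossing contributes at least $-1$. Equality holds if only the edge of degree $-1$ on its right side is used, or if both position-changing edges are used.

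If equality holds everywhere, then in each position either all arcs are used or none. Position $1$ is not used, and position $l+1$ is used exactly when $\sigma_l$ occurs negatively. These conditions determine one multicycle.
\end{proof}

Call a circulation \emph{inverted} if $b_e<0$ exactly for the edges of $\Pi$, and $n_v<0$ for the vertices of $\Pi$. Define $w(b)$ for it by \eqref{eq:w}. Here, for a vertex $v$ of $\Pi$ with outgoing edge $e\in\Pi$, we read $(q)_{n_v}/(q)_{b_e}$ as $\prod_{p=b_e+1}^{n_v}(1-q^p)$. This product vanishes if $n_v\ge0$, so the condition on $n_v$ may be dropped in sums. If $n_v<0$, it equals $(q)_{-b_e-1}/(q)_{-n_v-1}$ times $\pm$ a power of $q$. Thus every vertex contributes a $q$-multinomial coefficient times $\pm$ a power of $q$.

\begin{lem}\label{lem:linear}
If $b$ is inverted, then the exponent of $x$ in $w(b)$ is $g+d$ with $d\ge0$, and all $|b_e|$ and $|n_v|$ are at most $d+1$.
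\end{lem}

\begin{proof}
The exponent is $g+d$ with $d=\deg(b+\Pi)$. Stretch each vertex $v$ into an edge that carries $n_v$, and reverse all edges that lie on $\Pi$. Then $b+\Pi$ becomes a non-negative circulation, hence a sum of simple cycles. Adding one of these cycles to $\Pi$, with the original orientations, gives another multicycle. So each cycle has degree at least $1$, and there are at most $d$ of them.
\end{proof}

Let $|\Pi|$ be the number of cycles of $\Pi$. By Lemma \ref{lem:linear} the series
\begin{equation}\label{eq:G}
G(x,q)=(-1)^{|\Pi|}\sum_{b\text{ inverted}}w(b)\ \in\ x^g\,\Z[q^{\pm1}][[x]]
\end{equation}
is well defined. Let $D(x)$ be $\Delta_K(x)$, normalized to be a polynomial with $D(0)\ne0$. Note that $D(1)\neq0$.

\begin{lem}\label{lem:rational}
Write $G(x,\zeta e^{-h})=\sum_pG_{\zeta,p}(x)h^p$.
\begin{enumerate}
\item $G_{\zeta,p}(x)=P_p(x)/D(x^\ell)^{e_p}$, where $e_p\le C(p+1)$ and $P_p$ is a polynomial of degree at most $C\ell(p+1)$.
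\item Modulo any power of $x^\ell-1$, the function $G_{\zeta,p}$ equals the sum over all states of the coefficients of $h^p$ in $W_\sigma(x,\zeta e^{-h})$.
\end{enumerate}
\end{lem}

The sum in (2) is finite by Lemma \ref{lem:finite}. For $\zeta=1$, part (2) and \eqref{eq:R} give \eqref{eq:MMR}. So \eqref{eq:G} is the series $G$ of Section 2.

\begin{proof}
We begin with a classical identity, in which the $u_e$ are independent variables. Let $\alpha,\gamma$ be non-negative integer vectors indexed by the vertices, and consider
\begin{equation}\label{eq:H}
\sum_{\bar b}\frac{\prod_v\bar n_v!}{\prod_e\bar b_e!}\,u^{\bar b},\qquad
\bar n_v=\operatorname{out}_v(\bar b)+\alpha_v=\operatorname{in}_v(\bar b)+\gamma_v .
\end{equation}
The sum runs either over $\bar b\ge0$, or over the $\bar b$ that are negative exactly on $\Pi$. In the second case we read $\bar n_v!/\bar b_e!$ as $(\bar b_e+1)\cdots\bar n_v$ along $\Pi$, and multiply the sum by $(-1)^{|\Pi|}$. We claim that both sums are expansions of the same rational function $H_{\alpha,\gamma}(u)$, namely the coefficient of $\xi^\alpha\eta^\gamma/\alpha!\gamma!$ in
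\begin{equation}\label{eq:Good}
\exp\big(\eta\cdot(I-M)^{-1}\xi\big)/\det(I-M).
\end{equation}

Put $L_v=(MX)_v+\xi_v$ with $\xi$ small, and integrate $e^{\eta\cdot X}\prod_v dX_v/(2\pi i(X_v-L_v))$ over the unit torus. If all $u_e$ are small, the integral is \eqref{eq:Good} by Good's residue formula \cite{Good}. Expanding $1/(X_v-L_v)=\sum_{n\ge0}L_v^nX_v^{-n-1}$ gives the first sum.

Now let $u_e$ be large for $e\in\Pi$ and small otherwise, and let $\pi$ be the permutation of the vertices defined by $\Pi$. For $v$ on $\Pi$ the form $X_v-L_v$ is dominated by $-u_eX_{\pi(v)}$. Dividing it by $-u_e$ brings us back to the first case, so the integral is $\operatorname{sgn}(\pi)$ times \eqref{eq:Good}. For these $v$ we expand $1/(X_v-L_v)=-\sum_{n<0}L_v^nX_v^{-n-1}$. This gives the second sum, with one sign $-1$ for each vertex of $\Pi$. The product of these signs with $\operatorname{sgn}(\pi)$ is $(-1)^{|\Pi|}$, and the claim follows.

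Next let $q=\zeta e^{-h}$, and write $n=\ell\bar n+n^0$ with $0\le n^0<\ell$. Expanding the logarithms of the factors $1-q^p$ and summing powers of $p$ gives
$$(q)_n=\bar n!\,(\ell^2h)^{\bar n}\,(\zeta;\zeta)_{n^0}\exp\Big(\sum_{p\ge1}h^p\,\pi_{p,n^0}(\bar n)\Big),$$
with polynomials $\pi_{p,n^0}$ of degree at most $p+1$. The resulting formula for $(q)_n/(q)_{n-1}$ is a polynomial identity in $\bar n$ at each order in $h$. So the quotients $(q)_{n_v}/(q)_{b_e}$ are given by the same expression for negative arguments.

Write $b=\ell\bar b+b^0$ in the same way, and fix the residues $b^0$. The circulation condition becomes the condition in \eqref{eq:H}, where $\alpha_v,\gamma_v\in\{0,1,2\}$ are the carries of the outflow and inflow of $b^0$. The number $\zeta^{B(b)}$ is constant, and $(-1)^t\zeta^{-\eps t(t-1)/2}$ is a constant times $(-1)^{\bar t}$. The power of $\ell^2h$ in $w(b)$ is $\sum_v\alpha_v\ge0$. Therefore the coefficient of $h^p$ in $w(b)$ is
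$$x^{\frac{\omega-\nu+1}2+\deg b^0}\;Q(\bar b)\;\frac{\prod_v\bar n_v!}{\prod_e\bar b_e!}\prod_eu_e(x^\ell)^{\bar b_e},$$
where $Q$ is a polynomial of degree at most $2p$. It is the same polynomial for non-negative and for inverted circulations.

Multiplying the terms of \eqref{eq:H} by $Q(\bar b)$ amounts to applying $Q(u_e\partial/\partial u_e)$ to $H_{\alpha,\gamma}$. The result is a polynomial of degree at most $C(p+1)$, divided by a power of $\det(I-M)$ with exponent at most $C(p+1)$. In the inverted sum we may substitute $u_e=u_e(x^\ell)$, by Lemma \ref{lem:linear}. Summing over $b^0$ proves (1).

For (2), apply the same computation to the formal power series $\sum_{b\ge0}w(b)T^{\sum b_e}$. It equals $\sum_\sigma W_\sigma T^{|\sigma|}$, where $|\sigma|$ is the sum of the labels. Its coefficient of $h^p$ is a quotient of two elements of $\C[x^{\pm1},T]$ that specialize at $T=1$ to the numerator and denominator just found. By Lemma \ref{lem:finite}, this coefficient is a polynomial in $T$ modulo any power of $x^\ell-1$. Clear the denominator and set $T=1$. Since $D(1)\ne0$, this proves (2).
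\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:tails}]
Here $\Pi$ is empty, so $G=\sum_\sigma W_\sigma$, and $\Phi_0=1$ by Lemma \ref{lem:multi}. Put $n=N-1$, and let $\sigma$ be a state with largest label $\Lambda\le n$. At $x=q^N$ each crossing contributes $q^{i'(n-j')}$ times a polynomial in $q$.

Let $\Lambda_l$ be the largest label in position $l$, and let $\Lambda_0=0$. Start at an arc with label $\Lambda_l$ and move up in position $l$ until the next crossing $\sigma_{l-1}$, or until the base arc if $l=1$. The label on arrival is at most $\Lambda_{l-1}$. On the way we pass only crossings $\sigma_l$. Each changes the label from $i$ to $j'\ge i-i'$, and if $j'<i$ then $i'(n-j')\ge\int_{j'}^i(n-y)\,dy$. The intervals $[\Lambda_{l-1},\Lambda_l]$ with $\Lambda_{l-1}<\Lambda_l$ cover $[0,\Lambda]$. So $q^{-gn}W_\sigma(q^N,q)$ has lowest degree at least $\int_0^\Lambda(n-y)\,dy\ge n\Lambda/2$.

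Thus the states with $\Lambda\ge2m+2$ contribute nothing to $q^{-gn}J_{K,N}$ below degree $(m+1)n$. By Lemma \ref{lem:linear} they contribute nothing to $\Phi_0,\dots,\Phi_m$. The remaining states are finite in number, and their weights are polynomials in $x$.
\end{proof}

\subsection{Proof}

We first bound the coefficients $f_m$ near $\zeta$. Then we show that this bound and Lemma \ref{lem:rational} allow us to expand $Z_{K,r}$ term by term. Finally we identify the expansion.

\begin{lem}\label{lem:growth}
The exponents of $q$ in $f_m$ are at most $C(m+1)^2$ in absolute value, and the absolute values of its coefficients sum to at most $e^{C(m+1)}$. For each $\zeta$ there are $h_0,C_0>0$ such that for all $m$ and all complex $h$ with $|h|\le h_0$,
$$|f_m(\zeta e^{-h})|\le C_0\exp\big(Cm/\ell+C|h|m^2\big).$$
\end{lem}

\begin{proof}
By Lemma \ref{lem:linear}, $f_m$ is a sum of at most $(m+2)^C$ terms. Each is $\pm q^e$, with $|e|\le C(m+1)^2$, times at most $2c$ binomials $\binom nk_q$ with $n\le m+2$. This gives the first two claims. For the third it suffices to show that, for $q=\zeta e^{-h}$ and small $|h|$,
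$$\Big|\binom nk_{\!q}\Big|\le2^\ell\,3^{n/\ell}\,e^{2|h|n^2}.$$

The number $q^{k(k-1)/2}\binom nk_q$ is a coefficient of $\prod_{p=0}^{n-1}(1+q^py)$, so it is bounded by the maximum of this product on $|y|=1$. At $h=0$ we have $\prod_{p=0}^{\ell-1}(1+q^py)=1-(-y)^\ell$. Hence for small $|h|$ the absolute values of the coefficients of this block sum to at most $3$. Split the $n$ factors into blocks of $\ell$ and fewer than $\ell$ single factors. On $|y|=1$ each block is at most $3e^{\ell|h|n}$ and each single factor is at most $2e^{|h|n}$. The bound follows.
\end{proof}

The next lemma is the analytic part of the proof. The threshold $r_0$ in it does not depend on $\ell$, $h_0$ or $C_0$.

\begin{lem}\label{lem:analytic}
Suppose that the roots of $D$ satisfy \eqref{eq:roots}, and let $C\ge1$. There is an $r_0=r_0(D,C)$ with the following property. Let $y_m(h)=\sum_py_{m,p}h^p$, $m\ge0$, be holomorphic on a disc $|h|\le h_0$, and assume:
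\begin{enumerate}
\item[(A)] $|y_m(h)|\le C_0\exp(Cm/\ell+C|h|m^2)$ on this disc;
\item[(B)] $R_p(x):=\sum_my_{m,p}x^m$ equals $P_p(x)/D(x^\ell)^{e_p}$, where $e_p\le C(p+1)$ and $P_p$ is a polynomial of degree at most $C\ell(p+1)$.
\end{enumerate}
Then for $r\ge r_0$, as $h\to0^+$,
$$\sum_{m\ge0}y_m(h)\,e^{-rhm^2}\ \sim\ \sum_{p,k\ge0}h^p\,\frac{(-rh)^k}{k!}\,\big((x\partial_x)^{2k}R_p\big)(1).$$
\end{lem}

\begin{proof}
By \eqref{eq:roots} there is a $\lambda\in(0,1)$ such that $D$ has no zero on the compact set
$$\Omega=\{0\}\cup\{e^s:\ |\im s|\le\pi,\ \re s\le-\lambda|\im s|\}.$$
Let $\Omega_\ell=\{x:x^\ell\in\Omega\}$. On $\Omega_\ell$ we have $|x|\le1$, and $|D(x^\ell)|$ has a positive lower bound that does not depend on $\ell$. The boundary of $\Omega_\ell$ is the image under $\exp$ of the sawtooth
$$\Gamma=\{\,it-\lambda\operatorname{dist}(t,\tfrac{2\pi}\ell\Z)\ :\ t\in\R\,\}.$$

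\emph{Step 1: a factorial bound.} For large $p$ apply Cauchy's estimate on the circle $|h|=1/(\ell^2(p+1))$. By (A), for $m\le C\ell(p+1)$,
$$|y_{m,p}|\le C_0\,\big(\ell^2(p+1)\big)^p\,e^{(C^2+C^3)(p+1)}.$$
By (B), these numbers determine $P_p$, which is a truncation of the series $D(x^\ell)^{e_p}R_p(x)$. Hence there is a constant $E$, depending only on $D$, $\lambda$ and $C$, such that
\begin{equation}\label{eq:Gevrey}
\sup_{\Omega_\ell}|R_p|\le C_1\big(E\ell^2(p+1)\big)^p\qquad\text{for all }p.
\end{equation}
The constant $C_1$ may depend on all the data, and it absorbs the small values of $p$. We put $r_0=3C+1+EC^2$.

\emph{Step 2: truncation.} For small $h>0$ let $p_h=\lfloor1/(2E\ell^2h)\rfloor$, and put
$$S_h(x)=\sum_{p<p_h}h^pR_p(x)=\sum_{m\ge0}s_m(h)x^m.$$
Cauchy's estimate on the circle of radius $3h$ gives
$$|y_m(h)-s_m(h)|\le2C_0\exp\big(Cm/\ell+3Chm^2-p_h\big).$$
We have $Cm/\ell-EC^2hm^2\le1/(4E\ell^2h)$ for every $m$. So for $r\ge r_0$,
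$$\sum_m|y_m(h)-s_m(h)|\,e^{-rhm^2}\le2eC_0\,e^{-1/(4E\ell^2h)}\sum_me^{-hm^2},$$
which is smaller than any power of $h$. We may therefore replace $y_m$ by $s_m$.

For $p<p_h$ we have $E\ell^2(p+1)h\le\frac12$. So \eqref{eq:Gevrey} shows that for each fixed $n$,
\begin{equation}\label{eq:trunc}
S_h=\sum_{p<n}h^pR_p+O(h^n)\qquad\text{uniformly on }\Omega_\ell .
\end{equation}

\emph{Step 3: the contour.} The function $S_h$ is holomorphic on $\Omega_\ell$. Thus $\frac1{2\pi i}\oint_{\partial\Omega_\ell}S_h(x)x^{-m-1}dx$ equals $s_m(h)$ for $m\ge0$, and vanishes for $m<0$. Put $x=e^s$ and use Poisson summation,
$$\sum_{m\in\Z}e^{-ms-rhm^2}=\sqrt{\pi/rh}\,\sum_{n\in\Z}e^{(s+2\pi in)^2/4rh}.$$
Unfolding the sum over $n$ gives
$$\sum_{m\ge0}s_m(h)\,e^{-rhm^2}=\frac1{2i\sqrt{\pi rh}}\int_\Gamma S_h(e^s)\,e^{s^2/4rh}\,ds .$$

On $\Gamma$ we have $\re(s^2)\le-(1-\lambda^2)(\im s)^2$. So the kernel in this integral has bounded total mass, and its absolute moment of order $2n$ is $O(h^n)$. Insert \eqref{eq:trunc}. Then replace each $R_p(e^s)$, which is bounded on $\Gamma$ and holomorphic at $s=0$, by its Taylor polynomial of degree $2n-1$. The total error is $O(h^n)$. For the monomials $s^k$ we can move $\Gamma$ to the imaginary axis. The odd ones integrate to zero, and $s^{2k}/(2k)!$ integrates to $(-rh)^k/k!$.
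\end{proof}

\begin{lem}\label{lem:Gauss}
Let $\ell\ge2$ and $Y=S^3_{1/r}(K)$, and let $\psi(m)$ be the value of $q^{rm(m+1)}[2m+1]$ at $q=\zeta$. Then
$$\tau_\zeta(Y)=-\frac1{2\ell}\sum_{a,m=1}^{\ell}\psi(m)\,\zeta^{-am}\,(\zeta^{-a}-1)\,J_{K,a}(\zeta).$$
\end{lem}

\begin{proof}
The manifold $Y$ is surgery on $K$ with framing $0$, together with a meridian of $K$ with framing $-r$. Choose $\zeta^{1/4}$ of order $4\ell$. By the definition of the invariant \cite{KM},
$$\tau_\zeta(Y)=\kappa\sum_{a,b=1}^{\ell-1}J_{K,a}(\zeta)\,[a]\,[ab]\,[b]\,\zeta^{r(b^2-1)/4},$$
where $\kappa$ does not depend on $K$. By the cyclotomic expansion \cite{Hab}, $J_{K,a}(\zeta)$ depends only on $\pm a$ modulo $\ell$. So the terms with even $b$ cancel under $a\mapsto\ell-a$.

For $b=2m+1$ the product $[a][ab]$ is a constant times $\zeta^{a(m+1)}+\zeta^{-a(m+1)}-\zeta^{am}-\zeta^{-am}$. Hence the sum over $a$ is a constant times $\sum_{a=1}^\ell\zeta^{-am}(\zeta^{-a}-1)J_{K,a}(\zeta)$. This sum and $\psi(m)$ both have period $\ell$ in $m$, and both change sign under $m\mapsto-1-m$. So $\tau_\zeta(Y)$ is the double sum of the lemma, times a constant that does not depend on $K$. For the unknot $Y=S^3$, and the double sum is $\ell(\psi(-1)-\psi(0))=-2\ell$.
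\end{proof}

We can now finish the proof of Main Theorem \ref{main}. For large $r$, the first two claims of Lemma \ref{lem:growth} show that $2Z_{K,r}$ is a Laurent series with integer coefficients that converges for $0<|q|<1$.

Fix $\zeta$ and put $q=\zeta e^{-h}$. Then
$$-2Z_{K,r}(q)=\sum_my_m(h)\,e^{-rhm^2},\qquad y_m(h)=f_m(q)\cdot[2m+1]\,q^{rm}\zeta^{rm^2}.$$
Condition (A) follows from Lemma \ref{lem:growth}, once we shrink $h_0$ below $1/(r\ell)$. For (B), the coefficient of $h^p$ in $[2m+1]q^{rm}\zeta^{rm^2}$ is a polynomial in $m$ of degree at most $p+1$ on each residue class modulo $\ell$. Restricting a series $P(x)/D(x^\ell)^e$ to a residue class only deletes terms of $P$. Multiplying its coefficients by $m$ raises $e$ by one and $\deg P$ by at most $\ell\deg D$. So (B) follows from Lemma \ref{lem:rational}(1). In both conditions $C$ depends only on $\beta$. Hence Lemma \ref{lem:analytic} applies for all $r\ge r_0$, with one $r_0$ for all $\zeta$.

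To describe the expansion, write
$$F(x,q)=\sum_pF_p(x)h^p,\qquad q^{rm(m+1)}[2m+1]=\sum_k\psi_k(m)h^k .$$
We have $\psi_k(m)=\sum_{a=1}^\ell\pi_{k,a}(m)\zeta^{am}$, with polynomials $\pi_{k,a}$ of degree at most $2k+1$. For a rational function $R$ that is regular at the $\ell$-th roots of unity put
$$\langle\psi_k,R\rangle=\sum_{a=1}^\ell\big(\pi_{k,a}(x\partial_x)R\big)(\zeta^a).$$
If $R=\sum_m c_mx^m$, this is the value at $x=1$ of the rational function $\sum_m\psi_k(m)c_mx^m$. It vanishes if $R$ is divisible by $(x^\ell-1)^{2k+2}$. Lemma \ref{lem:analytic} now says that
\begin{equation}\label{eq:expansion}
-2Z_{K,r}(\zeta e^{-h})\sim\sum_{p,k\ge0}h^{p+k}\langle\psi_k,F_p\rangle .
\end{equation}

For a state $\sigma$, let $U_\sigma\in\Z[q^{\pm1}]$ be obtained from $(x^{-1}-1)W_\sigma(x,q)$ by replacing each $x^m$, $m\in\Z$, by $q^{rm(m+1)}[2m+1]$. The Taylor series of $U_\sigma(\zeta e^{-h})$ is the right side of \eqref{eq:expansion} with $(x^{-1}-1)W_\sigma$ in place of $F$. By Lemma \ref{lem:finite}(2), all but finitely many $U_\sigma$ vanish to any given order at any given root of unity. So for each $n$ almost all $U_\sigma$ are divisible by $(q)_n$, and $U=\sum_\sigma U_\sigma$ converges in Habiro's ring. By Lemma \ref{lem:rational}(2), the Taylor series of $U(\zeta e^{-h})$ is the right side of \eqref{eq:expansion}.

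It remains to compute $U(\zeta)=\langle\psi_0,F_0\rangle$. By Lemma \ref{lem:rational}(2), Lemma \ref{lem:finite}(1) and \eqref{eq:R}, we have $G_{\zeta,0}(\zeta^a)=J_{K,a}(\zeta)$ for all $a\ge1$. If $\ell\ge2$, then $\psi_0=\psi$ is periodic and $\pi_{0,a}=\frac1\ell\sum_{m=1}^\ell\psi(m)\zeta^{-am}$. So $U(\zeta)=-2\tau_\zeta(Y)$ by Lemma \ref{lem:Gauss}. If $\ell=1$, then $\psi_0(m)=2m+1$ and $U(1)=2F_0'(1)+F_0(1)=-2$.

Thus $U$ and $-2I_Y$ have the same value at every root of unity, so they are equal. By \eqref{eq:expansion}, the asymptotic expansion of $Z_{K,r}(\zeta e^{-h})$ is the Taylor series of $I_Y(\zeta e^{-h})$, whose constant term is $\tau_\zeta(Y)$. \qed

\begin{thebibliography}{GPPV20}

\bibitem[AD11]{AD11}
C.~Armond and O.~T. Dasbach, \emph{Rogers--Ramanujan type identities and the head and tail of the colored Jones polynomial}, arXiv:1106.3948 (2011).

\bibitem[AD13]{AD13}
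C.~Armond and O.~T. Dasbach, \emph{The head and tail of the colored Jones polynomial for adequate knots}, arXiv:1310.4537 (2013).

\bibitem[AM22]{AM}
J.~E. Andersen and W.~E. Misteg{\aa}rd, \emph{Resurgence analysis of quantum invariants of Seifert fibered homology spheres}, J. Lond. Math. Soc. \textbf{105} (2022).

\bibitem[Arm13]{Arm13}
C.~Armond, \emph{The head and tail conjecture for alternating knots}, Algebr. Geom. Topol. \textbf{13} (2013), 2809--2826.

\bibitem[BBL08]{BBL}
A.~Beliakova, C.~Blanchet and T.~T.~Q. L\^e, \emph{Unified quantum invariants and their refinements for homology 3-spheres with 2-torsion}, Fund. Math. \textbf{201} (2008).

\bibitem[CGP23]{CGP}
F.~Costantino, S.~Gukov and P.~Putrov, \emph{Non-semisimple TQFT's and BPS $q$-series}, SIGMA \textbf{19} (2023).

\bibitem[GL08]{GL08}
S.~Garoufalidis and T.~T.~Q. L\^e, \emph{Gevrey series in quantum topology}, J. Reine Angew. Math. \textbf{618} (2008).

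\bibitem[GL15]{GL15}
S.~Garoufalidis and T.~T.~Q. L\^e, \emph{Nahm sums, stability and the colored Jones polynomial}, Res. Math. Sci. \textbf{2} (2015).

\bibitem[GM21]{GM}
S.~Gukov and C.~Manolescu, \emph{A two-variable series for knot complements}, Quantum Topol. \textbf{12} (2021), 1--109.

\bibitem[Goo60]{Good}
I.~J. Good, \emph{Generalizations to several variables of Lagrange's expansion, with applications to stochastic processes}, Proc. Cambridge Philos. Soc. \textbf{56} (1960), 367--380.

\bibitem[GPPV20]{GPPV}
S.~Gukov, D.~Pei, P.~Putrov and C.~Vafa, \emph{BPS spectra and 3-manifold invariants}, J. Knot Theory Ramifications \textbf{29} (2020).

\bibitem[GW26]{GW}
S.~Garoufalidis and C.~Wheeler, \emph{A lift of the colored Jones polynomial of a knot}, arXiv:2603.01619 (2026).

\bibitem[Hab08]{Hab}
K.~Habiro, \emph{A unified Witten--Reshetikhin--Turaev invariant for integral homology spheres}, Invent. Math. \textbf{171} (2008), 1--81.

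\bibitem[Hik05]{Hik}
K.~Hikami, \emph{On the quantum invariant for the Brieskorn homology spheres}, Internat. J. Math. \textbf{16} (2005).

\bibitem[Hir01]{Hir}
E.~Hironaka, \emph{The Lehmer polynomial and pretzel links}, Canad. Math. Bull. \textbf{44} (2001), 440--451.

\bibitem[KM91]{KM}
R.~Kirby and P.~Melvin, \emph{The 3-manifold invariants of Witten and Reshetikhin--Turaev for $sl(2,\mathbb C)$}, Invent. Math. \textbf{105} (1991), 473--545.

\bibitem[LZ99]{LZ}
R.~Lawrence and D.~Zagier, \emph{Modular forms and quantum invariants of 3-manifolds}, Asian J. Math. \textbf{3} (1999), 93--107.

\bibitem[Mur24]{Mur}
Y.~Murakami, \emph{A proof of a conjecture of Gukov--Pei--Putrov--Vafa}, Comm. Math. Phys. \textbf{405} (2024).

\bibitem[Par20]{Par20}
S.~Park, \emph{Large color $R$-matrix for knot complements and strange identities}, J. Knot Theory Ramifications \textbf{29} (2020).

\bibitem[Par21]{Par21}
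S.~Park, \emph{Inverted state sums, inverted Habiro series, and indefinite theta functions}, arXiv:2106.03942 (2021).

\bibitem[Roz98]{Roz}
L.~Rozansky, \emph{The universal $R$-matrix, Burau representation, and the Melvin--Morton expansion of the colored Jones polynomial}, Adv. Math. \textbf{134} (1998), 1--31.

\bibitem[Thu80]{Thu}
W.~P. Thurston, \emph{The geometry and topology of three-manifolds}, Princeton lecture notes, 1980.

\bibitem[Whe25]{Whe}
C.~Wheeler, \emph{Quantum modularity for a closed hyperbolic three-manifold}, SIGMA \textbf{21} (2025).

\bibitem[Wil22]{Wil}
S.~Willetts, \emph{A unification of the ADO and colored Jones polynomials of a knot}, Quantum Topol. \textbf{13} (2022).

\end{thebibliography}

\end{document}
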